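# Sharp Bott Vanishing for D-bar Sparks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be the normal bundle of a holomorphic foliation of codimension $q$. A polynomial of weight $k$ in the refined Chern classes of $N$ was known to be flat when $k>2q$. It is shown that the exact range for flatness is $k>q$, and that for $k>2q$ the class in $H^{2k-1}(X,\mathcal O^\times)$ comes from the roots of unity. In Deligne cohomology the latter holds for $k>3q$. Compact examples of infinite order are constructed.

As an application, the rationality conjecture of Baum and Bott is proved in all weights $k>3q$, with no hypothesis on the singularities.

**Table of Contents**

0. Introduction
1. Refined Chern Classes
2. Bott Vanishing in the Sharp Range
3. Reduction to Roots of Unity
4. A Family of Compact Examples
5. Classes of Infinite Order
6. Rationality of Baum–Bott Residues

Appendix A. Chern Numbers of Towers

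## 0. INTRODUCTION

Around 1970 Bott found that the characteristic ring of the normal bundle of a foliation vanishes above a degree fixed by the codimension [4]. Cheeger and Simons showed that secondary classes survive in its place [7]. Harvey and Lawson brought these ideas into their theory of $\bar\partial$-sparks [12], where a holomorphic bundle has refined Chern classes $\hat d_j\in H^{2j-1}(X,\mathcal O^\times)$.

Give $c_j$ weight $j$, and let $P\in R=\mathbb Z[c_1,\dots,c_q]$ be homogeneous of weight $k\ge1$. Let $N$ be the normal bundle of a holomorphic foliation of codimension $q\geq 1$ on a complex manifold $X$. By [12, Thm. 13.2], if $k>2q$ the class $P(\hat d(N))$ is *flat*, that is, it comes from $H^{2k-1}(X;\mathbb C^\times)$. Hao extended this to Deligne cohomology in the same range [11, §9].

We improve both the range and the conclusion. Call a class *cyclotomic* if it comes from cohomology with coefficients in the group of roots of unity. On a compact manifold this means that it is torsion.

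**Theorem A.** *Consider the class $P(\hat d(N))\in H^{2k-1}(X,\mathcal O^\times)$.*

1. *If $k>q$, it is flat. If $k\le q$ and $P\ne0$, there is a foliation for which it is not flat.*
2. *If $k>2q$, it is cyclotomic.*
3. *If $k=q+1$ and $P$ is a monomial, it has infinite order for some foliation of a compact manifold.*

The group $H^{2k-1}(X,\mathcal O^\times)$ is the case $p=1$ of the Deligne group $H^{2k}_{\mathcal D}(X,\mathbb Z(p))$, and there is a theorem at every level $p$. Write $R_{\ge t}$ for the ideal spanned by the monomials of weight $\ge t$.

**Theorem B.** *Let $1\le p\le k$ and $p'=\min(p,q+1)$. Consider $P(\hat d(N))\in H^{2k}_{\mathcal D}(X,\mathbb Z(p))$.*

1. *If $k>q$, it is flat.*
2. *If $P\in R_{\ge q+1}\cdot R_{\ge p'}$, it is cyclotomic. This covers every $P$ when $k\ge 2q+p'$, and hence every level when $k>3q$.*
3. *It has infinite order for some foliation of a compact manifold in each of the following cases:*
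   - *$P$ is a monomial and $k\le q+p'$;*
   - *$P\neq0$ is arbitrary and $3k\le 2q+2\min(p,q)+1$.*

In particular, $\hat d_1(N)^k$ is cyclotomic for all foliations if and only if $k>q+p'$. In codimension one this is a complete answer.

There is a consequence for singular foliations. Baum and Bott attached residues to each compact component $Z$ of the singular set, and conjectured that these are rational in weights $k>q+1$ [2]. The cases known to us, due to Suwa [16], Brasselet and Suwa [6], and Corrêa and Seade [8], impose conditions on the singularities. The following imposes none.

**Theorem C.** *The Baum–Bott residue at $Z$ of a rational polynomial of weight $k>2q+\min(q,\dim Z)$ is rational. In particular the conjecture holds for $k>3q$, and at isolated singularities for $k>2q$.*

The flatness statements are a short deduction from Bott's argument for holomorphic foliations [4], [2] and the freedom in the choice of connection noted in [10], [11]. The cyclotomic statements rest on the product formulas of [7]. Lattices in $SL_b(\mathbb C)$ are a familiar source of secondary classes of foliations (see Asuke [1] and the references there). The work in §4 is to make such classes survive in Deligne cohomology.

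One would like to know that $R_{\ge q+1}\cdot R_{\ge p'}$ contains *all* polynomials whose class is always cyclotomic. We prove this only for $q=1$. For $q\ge2$ we do not know whether the bound $2q$ in Theorem A(2) is optimal, and the first undecided class is $\hat d_2(N)^2$ for $q=2$. The Baum–Bott conjecture is also left open below the range of Theorem C.

## 1. REFINED CHERN CLASSES

We recall what is needed from [7], [11] and [12]. Let $\hat{\mathbf H}^m(X)$ be the group of complex differential characters of degree $m$. An element $\alpha$ is a homomorphism from smooth $m$-cycles to $\mathbb C/\mathbb Z$ such that
$$\alpha(\partial w)\equiv\int_w\delta_1\alpha \pmod{\mathbb Z}$$
for a closed form $\delta_1\alpha$. It has an integral class $\delta_2\alpha$. The kernel of $\delta_1$ is $H^m(X;\mathbb C/\mathbb Z)$, and its elements are called flat. A smooth $m$-form $\phi$ defines a character $[\phi]$ by integration.

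Only odd degrees will occur. There the product is commutative, and for $\xi$ flat,
$$[\phi]*\beta=[\phi\wedge\delta_1\beta],\qquad \xi*\beta=\xi\cup\delta_2\beta. \tag{1.1}$$

A complex bundle with connection has natural Chern characters $\hat c_j(E,\nabla)\in\hat{\mathbf H}^{2j-1}(X)$. They obey the usual formulas for direct sums and tensor products, and vanish for $j>\operatorname{rank}E$. If $\Phi$ is the invariant $k$-linear form associated with $P$, then
$$P(\hat c(\nabla^1))-P(\hat c(\nabla^0))=[T],\qquad T=k\int_0^1\Phi(\nabla^1-\nabla^0,\Theta_t,\dots,\Theta_t)\,dt, \tag{1.2}$$
where $\Theta_t$ is the curvature of $(1-t)\nabla^0+t\nabla^1$.

**Lemma 1.1.** *Let $0\to E'\to E\to E''\to0$ be an exact sequence of bundles with connection in which the maps are parallel. Then $\hat c(E)=\hat c(E')*\hat c(E'')$.*

**Proof.** In a smooth splitting, the connection on $E$ differs from the direct sum connection by a strictly block-triangular form, and each $\Theta_t$ is block-triangular. On block-triangular matrices $\Phi$ depends only on the diagonal blocks. Hence $T=0$ in (1.2). $\square$

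Now let $X$ be a complex manifold, and let $F^p$ denote the smooth forms whose components have holomorphic degree $\ge p$. By [12, Prop. 14.3] and [11, Thm. 3.6 and Lemma 3.7],
$$H^{2k}_{\mathcal D}(X,\mathbb Z(p))=\frac{\{\alpha\in\hat{\mathbf H}^{2k-1}(X):\ \delta_1\alpha\in F^p\}}{\{[\phi]:\ \phi\in F^p\}}. \tag{1.3}$$
By (1.1) the product descends to the graded ring
$$D^*(X)=\mathbb Z\oplus\bigoplus_{k\ge1}H^{2k}_{\mathcal D}(X,\mathbb Z(k)).$$
Call a connection on a holomorphic bundle *compatible* if its $(0,1)$-part is $\bar\partial$.

**Proposition 1.2** (cf. [10], [11]). *For $\nabla$ compatible, $\hat c_j(E,\nabla)$ defines a class $\hat d_j(E)\in D^j(X)$ which is independent of $\nabla$. The total class $\hat d$ is multiplicative in exact sequences of holomorphic bundles.*

**Proof.** The curvature of a compatible connection lies in $F^1$, and two such connections differ by a $(1,0)$-form. So the $j$th Chern form and its transgression (1.2) both lie in $F^j$. Given an exact sequence, a partition of unity yields a compatible connection preserving the subbundle, and Lemma 1.1 applies. $\square$

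For $p\le k$, the class $P(\hat d(E))$ *at level $p$* is the image of $P(\hat c(E,\nabla))$ in (1.3). For $p=1$ it is the class of [12, §12], as one sees by taking $\nabla$ to be a canonical hermitian connection.

**Definition 1.3.** A class in (1.3) is **flat** if it has a representative in $H^{2k-1}(X;\mathbb C/\mathbb Z)$. It is **cyclotomic** if it has one in $H^{2k-1}(X;\mathbb Q/\mathbb Z)$.

Both properties pass from each level to the lower ones.

**Note 1.4.** Torsion classes are cyclotomic. Indeed, if $n\alpha=[\phi]$ with $\phi\in F^p$, then $\alpha-[\phi/n]$ is killed by $n$, so it is flat with values in $\mathbb Q/\mathbb Z$. The converse holds for compact $X$, because $H^*(X;\mathbb Q/\mathbb Z)$ is then a torsion group.

## 2. BOTT VANISHING IN THE SHARP RANGE

Suppose the foliation is given in distinguished charts by $w=\text{constant}$, where $w=(w_1,\dots,w_q)$. A **Bott connection** on $N$ is one whose connection matrix in each frame $\partial/\partial w_i$ is a combination of $dw_1,\dots,dw_q$ with smooth coefficients.

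The transition matrices of these frames are holomorphic functions of $w$ alone. Hence the condition is independent of the chart, and a partition of unity applied to the local trivial connections produces a Bott connection $\nabla$. It is compatible. Its curvature $\Theta$ lies in the ideal generated by the $q$ forms $dw_i$, so
$$P(c(\Theta))=0\qquad\text{whenever } P \text{ has weight}>q. \tag{2.1}$$

**Theorem 2.1.** *If $k>q$, then $P(\hat d(N))$ is flat at every level $p\le k$.*

**Proof.** By Proposition 1.2 the class is represented by $P(\hat c(N,\nabla))$ for a Bott connection $\nabla$. This character is flat by (2.1). $\square$

**Proposition 2.2.** *If $k\le q$ and $P\ne0$, there is a foliation of a compact manifold for which $P(\hat d(N))$ has infinite order and is not flat, at every level.*

**Proof.** The Chern numbers of the $k$-dimensional products of projective spaces form a nonsingular matrix [13, §16]. So one such product $Y$ has $P(c(Y))\ne0$. Let $C$ be an elliptic curve, and foliate $Y\times C^{q-k}\times C$ by the last factor. Then $\delta_2P(\hat d(N))=P(c(N))$ has infinite order. On a compact manifold, $\delta_2$ of a flat class is torsion. $\square$

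## 3. REDUCTION TO ROOTS OF UNITY

**Proposition 3.1.** *Let $\xi$ be a flat character and $\beta$ any character. Then*
$$\xi*\beta=\tau+[\phi\wedge\delta_1\beta],$$
*where $\phi$ is a closed form and $\tau\in H^*(X;\mathbb Q/\mathbb Z)$. In particular, a product of two flat characters has values in $\mathbb Q/\mathbb Z$.*

**Proof.** Choose a $\mathbb Q$-linear splitting $\mathbb C=\mathbb Q\oplus L$, so that $\mathbb C/\mathbb Z=\mathbb Q/\mathbb Z\oplus L$. Regard $\xi$ as a homomorphism on homology. Its $L$-component is a complex cohomology class, represented by a closed form $\phi$. Thus $\xi=\tau_0+[\phi]$, where $\tau_0$ has values in $\mathbb Q/\mathbb Z$. Now apply (1.1), with $\tau=\tau_0\cup\delta_2\beta$. $\square$

**Lemma 3.2.** *If $t\ge1$, then $R_{\ge 2q+t}\subset R_{\ge q+1}\cdot R_{\ge t}$.*

**Proof.** Given a monomial of weight $\geq 2q+t$, collect its factors one at a time until their total weight first reaches $t$. That weight is at most $t-1+q$, so the remaining factors have weight at least $q+1$. $\square$

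**Theorem 3.3.** *If $P\in R_{\ge q+1}\cdot R_{\ge p'}$, and in particular if $k\ge2q+p'$, then $P(\hat d(N))$ is cyclotomic at level $p$. If $P\in R_{\ge q+1}\cdot R_{\ge q+1}$, then for every Bott connection the character $P(\hat c(N,\nabla))$ itself has values in $\mathbb Q/\mathbb Z$.*

**Proof.** We may assume that $P=P'P''$ is a product of monomials with $P'$ of weight $>q$. Let $\nabla$ be a Bott connection. Then $P'(\hat c(N,\nabla))$ is flat by (2.1), and Proposition 3.1 gives
$$P(\hat c(N,\nabla))=\tau+[\phi\wedge P''(c(\Theta))].$$
If $P''$ has weight $\ge p$, the last form lies in $F^p$ and so vanishes in (1.3). If $P''$ has weight $>q$, it is zero by (2.1). The assertion for $k\ge 2q+p'$ follows from Lemma 3.2. $\square$

This proves parts (1) and (2) of Theorems A and B.

**Remark 3.4.** The roots of unity cannot be replaced by a finite group in any weight. The argument is that of Bott and Heitsch [5].

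Given $P\ne0$, choose integers $a_1,\dots,a_q$ whose elementary symmetric functions satisfy $P(e(a))\ne0$, and a prime $\ell$ not dividing $P(e(a))$. For $n>k$ the manifold $B=(\mathbb C^n-0)/\langle2,e^{2\pi i/\ell}\rangle$ is the product of a circle and a lens space. It carries a flat line bundle $L$ with $c_1(L)^k$ of order $\ell$. Suspend over $B$ a linear action of $\mathbb Z/\ell$ on $\mathbb P^q$ having a fixed point with weights $a_i$. On the corresponding leaf $N=\bigoplus L^{a_i}$, so $P(c(N))$ restricts to a class of order $\ell$.

## 4. A FAMILY OF COMPACT EXAMPLES

Fix $k>q$ and an integer $b$ with $2\le b\le q+1$, and set $r=q+1-b$. Let $V=\mathbb C^b$ and $G=SL(V)$. Let $\Gamma\subset G$ be a torsion-free cocompact lattice [3]. The closed aspherical manifold $M=\Gamma\backslash G/SU(b)$ carries a flat bundle with fibre $V$. Denote its Chern characters by
$$\xi_j\in H^{2j-1}(M;\mathbb C/\mathbb Z).$$
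Note that $\xi_1=0$. The following fact is classical.

**Lemma 4.1.** *The image of $\xi_b$ in $H^{2b-1}(M;\mathbb C/\mathbb Q)$ is nonzero.*

**Proof.** On $\Gamma\backslash G$ the flat bundle is framed by the columns of $g$, with connection form $g^{-1}dg$. By (1.2), $\xi_b$ pulls back to $[T]$, where $T$ is the left-invariant holomorphic form which transgresses $c_b$. Its class is one of the primitive generators of $H^*(\mathfrak g)$, for $\mathfrak g=\mathfrak{sl}_b(\mathbb C)$. Therefore $T-\bar T$ is nonzero in the cohomology $H^*(\mathfrak g)\otimes H^*(\bar{\mathfrak g})$ of all left-invariant forms. Averaging over $\Gamma\backslash G$ shows that this cohomology injects into $H^*(\Gamma\backslash G;\mathbb C)$. So $T$ has a period which is not real. $\square$

The proof also shows that the flat bundle is holomorphically trivial on $\Gamma\backslash G$. We therefore need a different complex manifold as base.

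**The base.** Take $n\ge2k+b+2$, and let $U\subset\mathbb P(\operatorname{Hom}(\mathbb C^n,V))$ be the set of surjective maps. Its complement has codimension $n-b+1$. Since $U$ is a principal $PGL(V)$-bundle over a Grassmannian, $\Gamma$ acts on it freely, properly and with compact quotient. Let $x$ be the hyperplane class.

**The fibre.** Consider a tower
$$Y=Y_r\to\dots\to Y_0=\mathbb P(V),\qquad Y_i=\mathbb P(\mathcal O\oplus L_i),$$
where $\mathbb P$ denotes lines and $L_i$ is a tensor product of integral powers of the bundles $\mathcal O(1)$ of $Y_0,\dots,Y_{i-1}$. Write $h,u_1,\dots,u_r$ for the first Chern classes of the successive bundles $\mathcal O(1)$. Then $\ell_i=c_1(L_i)$ may be any integral linear form in $h,u_1,\dots,u_{i-1}$.

The manifold $Y$ has dimension $q$, and $G$ acts on it and on all these line bundles. Its cohomology has the basis
$$\mu=h^iu^\epsilon,\qquad 0\le i<b,\quad\epsilon\in\{0,1\}^r. \tag{4.1}$$
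Write $|\mu|=i+|\epsilon|\le q$ for the weight of $\mu$.

**The foliation.** Set
$$X=\Gamma\backslash(U\times Y).$$
This is a compact complex manifold, and the slices $U\times\{y\}$ define a holomorphic foliation whose normal bundle $N$ is induced by $TY$. All the line bundles above descend to $X$. Let $f:X\to M$ be a smooth map classifying the covering $U\times Y\to X$.

**Lemma 4.2.** *For coefficients in any $\mathbb Q$-vector space,*
$$H^{2k-1}(X)=\bigoplus_{a\ge0,\ \mu}f^*H^{2k-1-2a-2|\mu|}(M)\cdot x^a\mu .$$
*The class of a closed form in $F^p$ has no components with $a+|\mu|<p$.*

**Proof.** The method is common in the theory of higher-dimensional Kleinian groups (cf. [9]). Put $W=U\times Y$ and $\overline W=\mathbb P^{bn-1}\times Y$. By Scheja's theorem [15], removing an analytic set of codimension $c$ does not change the cohomology of a locally free sheaf in degrees $\le c-2$. Hence, for every $p\ge0$,
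$$\mathbb H^j(W,\Omega^{\ge p})=\mathbb H^j(\overline W,\Omega^{\ge p})\qquad\text{for } j\le 2k.$$
Since $\overline W$ is a tower of projective bundles, these groups have as a basis the monomials $x^a\mu$ of degree $j$ with $a+|\mu|\ge p$.

Each such monomial is represented on $X$ by a product of Chern forms, which is closed and lies in $F^p$. So the Leray–Hirsch argument applies in these degrees to the Cartan–Leray spectral sequence
$$H^i(\Gamma,\mathbb H^j(W,\Omega^{\ge p}))\ \Longrightarrow\ \mathbb H^{i+j}(X,\Omega^{\ge p}).$$
It shows that $\mathbb H^{2k-1}(X,\Omega^{\ge p})$ is the sum of the stated terms with $a+|\mu|\ge p$. This group is computed by the complex $F^p$, which gives the second assertion. The case $p=0$ gives the first with complex coefficients, hence with rational ones, and hence in general. $\square$

We now compute $\hat d(N)$. Let $\gamma_j$ be a variable of weight $j$ for $2\le j\le b$, put $\gamma_0=1$ and $\gamma_1=0$, and set
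$$\mathcal A=\mathbb Z[\gamma_2,\dots,\gamma_b,h,u_1,\dots,u_r]\Big/\Big(\sum_j\gamma_jh^{b-j},\ \ u_i(u_i+\ell_i)\Big).$$
This ring is free over $\mathbb Z[\gamma_2,\dots,\gamma_b]$ with basis (4.1). The Euler sequences
$$0\to\mathcal O\to V\otimes\mathcal O(1)\to TY_0\to0,\qquad 0\to\mathcal O\to(\mathcal O\oplus L_i)\otimes\mathcal O(1)\to T_{Y_i/Y_{i-1}}\to0$$
descend to $X$. By Proposition 1.2 they show that the defining relations of $\mathcal A$ hold in $D^*(X)$, when $\gamma_j$ is sent to $f^*\xi_j$ and $h,u_i$ are sent to the classes $\hat d_1$ of the line bundles. They also show that $\hat d(N)$ is the image of
$$c=\Big(\sum_j\gamma_j(1+h)^{b-j}\Big)\prod_{i=1}^r(1+y_i),\qquad y_i=2u_i+\ell_i .$$

Setting $\gamma_2=\dots=\gamma_{b-1}=0$ forces $\gamma_b=-h^b$ and gives the quotient ring
$$\bar{\mathcal A}=\mathbb Z[h,u_1,\dots,u_r]/(u_i(u_i+\ell_i)),$$
which is free over $\mathbb Z[h]$ on the $u^\epsilon$. Let $Q(h,y_1,\dots,y_r)$ be the polynomial obtained from $P$ by substituting for $c_j$ the part of weight $j$ in
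$$\big((1+h)^b-h^b\big)\prod_{i=1}^r(1+y_i). \tag{4.2}$$
The image of $P(c)$ in $\bar{\mathcal A}$ is then
$$Q=\sum_\epsilon a_\epsilon\,h^{k-|\epsilon|}u^\epsilon,\qquad a_\epsilon\in\mathbb Z. \tag{4.3}$$

**Proposition 4.3.** *Suppose $a_\epsilon\ne0$ for some $\epsilon$ with $|\epsilon|>k-2b$. Then $P(\hat d(N))$ has infinite order at every level $p$ with $k-b<p\le k$.*

**Proof.** Write $P(c)=\sum_\mu s_\mu(\gamma)\,\mu$ in $\mathcal A$. Each $s_\mu$ has weight $k-|\mu|>0$. So by (1.1) the class $P(\hat d(N))$ is represented by the flat character
$$\zeta=\sum_\mu f^*s_\mu(\xi)\cup\mu .$$

Since $k>q$, we have $k-|\epsilon|\ge k-r\ge b$, and by hypothesis $k-|\epsilon|<2b$. Thus $\mu_0=h^{k-b-|\epsilon|}u^\epsilon$ belongs to the basis (4.1) and has weight $k-b$. Comparison with (4.3) gives
$$s_{\mu_0}=-a_\epsilon\gamma_b+(\text{products of two or more }\gamma_j).$$
By Proposition 3.1, $s_{\mu_0}(\xi)=-a_\epsilon\xi_b$ in $H^{2b-1}(M;\mathbb C/\mathbb Q)$. This is nonzero by Lemma 4.1.

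Suppose the class were cyclotomic at level $p$. Then $\zeta=\tau+[\phi]$ with $\tau\in H^{2k-1}(X;\mathbb Q/\mathbb Z)$ and $\phi\in F^p$. Here $\phi$ is closed, because $\zeta$ is flat. Reduce the coefficients to $\mathbb C/\mathbb Q$. Since $|\mu_0|<p$, Lemma 4.2 shows that the $\mu_0$-component of $\zeta$ is zero, a contradiction. By Note 1.4 the class has infinite order. $\square$

## 5. CLASSES OF INFINITE ORDER

We now prove part (3) of Theorems A and B. By Proposition 2.2 we may assume $k>q$.

**Theorem 5.1.** *Suppose $q<k\le q+p'$ and*
$$P\left(\tbinom{q+1}{1},\dots,\tbinom{q+1}{q}\right)\ne0,$$
*as holds for every monomial. Then $P(\hat d(N))$ has infinite order at level $p$ for some foliation of a compact manifold.*

**Proof.** Take $b=q+1$, so that $r=0$ and $Y=\mathbb P^q$. Then (4.3) has a single term, whose coefficient is the number displayed. The hypothesis on $k$ says that $k<2b$ and $k-b<p$, so Proposition 4.3 applies. $\square$

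**Corollary 5.2.** *The class $\hat d_1(N)^k$ is cyclotomic at level $p$ for all foliations of codimension $q$ if and only if $k>q+p'$.*

**Proof.** For $k>q+p'$ we have $c_1^k\in R_{\ge q+1}\cdot R_{\ge p'}$, and Theorem 3.3 applies. Otherwise use Theorem 5.1 or Proposition 2.2. $\square$

With taller towers one can treat all polynomials in a smaller range.

**Theorem 5.3.** *Suppose $p\le q<k$ and $3k\le2q+2p+1$. Then for every $P\ne0$ of weight $k$ there is a foliation of a compact manifold for which $P(\hat d(N))$ has infinite order at level $p$, and so at all higher levels.*

**Proof.** Take $b=k-p+1\ge2$, so that $r=q+p-k$. The hypothesis says that $k\le2r+1$, and in particular $r\ge1$. No monomial of weight $k$ can then contain two factors of index $>r$. Hence
$$P=P_0+\sum_{s=1}^{b-1}c_{r+s}P_s\qquad\text{with } P_s\in\mathbb Z[c_1,\dots,c_r].$$

Let $e_j$ be the elementary symmetric functions of $y_1,\dots,y_r$. Under the substitution (4.2),
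$$c_j\mapsto e_j+O(h)\quad(j\le r),\qquad c_{r+s}\mapsto\tbinom bs\,e_r\,h^s+O(h^{s+1})\quad (1\le s\le b-1).$$
Let $s\ge0$ be the least index with $P_s\ne0$. The coefficient of $h^s$ in $Q$ is $P_0(e)$ if $s=0$, and $\binom bs e_rP_s(e)$ otherwise. In either case it is nonzero. So $Q$ has degree at least $k-b+1$ in the variables $y$.

Put $m=\max(0,k-2b+1)$. Then $m\le k-b+1$. Moreover $m\le r-1$, since $k-2b+1=2p-k-1$ and $p\le q$. By Proposition A.1 the tower can be chosen so that $a_\epsilon\ne0$ for some $\epsilon$ with $|\epsilon|=m>k-2b$. Since $p>k-b$, Proposition 4.3 completes the proof. $\square$

Taking $p=q$, we see that in $D^*(X)$ the refined Chern classes of normal bundles satisfy no universal relation, even modulo torsion, in weights up to $(4q+1)/3$. By Theorem 3.3 they do satisfy relations in weight $2q+2$.

**Remark 5.4.** The manifolds of §4 are not projective. Indeed, Reznikov proved that on a projective manifold the Deligne Chern classes of weight $\ge2$ of a flat bundle are torsion [14].

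## 6. RATIONALITY OF BAUM–BOTT RESIDUES

Let $\mathcal F\subset TX$ be a saturated involutive coherent subsheaf of generic corank $q$ on a complex manifold of dimension $n$. Let $Z$ be a compact connected component of the set where $N=TX/\mathcal F$ fails to be locally free. We recall the construction of the residues in [2].

Choose a neighbourhood $U$ of $Z$ which deformation retracts onto $Z$ and meets no other singularities. On $U$ take a finite resolution $E_\bullet\to N$ by real-analytic vector bundles. There are connections $\nabla_i$ on the $E_i$, a Bott connection $\nabla$ on $N|_{U-Z}$, and a compact neighbourhood $\Sigma\subset U$ of $Z$, such that all maps in the resolution are parallel on $U-\Sigma$. Let $\sigma=1+\sigma_1+\sigma_2+\cdots$ be the total Chern form of the virtual bundle $\sum(-1)^iE_i$.

For $P\in\mathbb Q[c_1,\dots,c_n]$ of weight $k>q$, the form $P(\sigma)$ is supported in $\Sigma$ by (2.1). The **residue** is its class
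$$\operatorname{Res}_P(\mathcal F,Z)\in H^{2k}_c(U;\mathbb C)\cong H_{2n-2k}(Z;\mathbb C).$$

**Theorem 6.1.** *If $k>2q+\min(q,\dim Z)$, then $\operatorname{Res}_P(\mathcal F,Z)\in H_{2n-2k}(Z;\mathbb Q)$.*

**Proof.** We may assume that $P$ is a monomial. Consider the total character
$$\hat\sigma=\prod_i\hat c(E_i,\nabla_i)^{(-1)^i}$$
on $U$, for which $\delta_1\hat\sigma=\sigma$. Breaking the resolution into short exact sequences and applying Lemma 1.1, we find that $\hat\sigma=\hat c(N,\nabla)$ on $U-\Sigma$. So for every smooth $2k$-chain $w$ in $U$ with boundary in $U-\Sigma$,
$$\int_wP(\sigma)\equiv P(\hat c(N,\nabla))(\partial w)\pmod{\mathbb Z}. \tag{6.1}$$
If the right side always lies in $\mathbb Q/\mathbb Z$, then $P(\sigma)$ defines a rational class in $H^{2k}(U,U-\Sigma)$, and the residue is rational.

If $P$ has a factor $c_j$ with $j>q$, the right side of (6.1) is zero, since $N$ has rank $q$ on $U-\Sigma$. Otherwise $P\in R$, and Lemma 3.2 gives $P=P'P''$, where $P'$ has weight $>q$ and $P''$ has weight $>\min(q,\dim Z)$. There are two cases.

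If $P''$ has weight $>q$, the right side of (6.1) lies in $\mathbb Q/\mathbb Z$ by Theorem 3.3.

If $P''$ has weight $>\dim Z$, then $P''(\sigma)$ is exact on $U$, because $U$ has the homotopy type of $Z$. Write $P''(\sigma)=d\psi$. Then $P(\sigma)=d(P'(\sigma)\wedge\psi)$, and $P'(\sigma)$ has compact support. So the residue is zero. $\square$

**Note 6.2.** The first case of the proof applies to every $P\in R_{\geq q+1}\cdot R_{\geq q+1}$. For example, the residue of $c_1^k$ is rational for $k\ge2q+2$. In codimension one, the only case of the conjecture which remains is $P=c_1^3$.

## APPENDIX A. CHERN NUMBERS OF TOWERS

We keep the notation of §4. Here is the algebraic fact used in Theorem 5.3.

**Proposition A.1.** *Let $0\le m\le r-1$. Let $Q(h,y_1,\dots,y_r)$ be a nonzero homogeneous integral polynomial which is symmetric in the $y_i$ and has degree at least $m$ in them. Then the forms $\ell_i$ can be chosen so that the coefficient of $u_1\cdots u_m$ in the image of $Q$ in $\bar{\mathcal A}$ is nonzero.*

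**Proof.** For $0\le t\le r$ let $\bar{\mathcal A}_t$ be the ring of the first $t$ stages of the tower, and let $\int_t:\bar{\mathcal A}_t\to\mathbb Z[h]$ take the coefficient of $u_1\cdots u_t$. Call a homogeneous polynomial $S(h,y)$ *$t$-null* if
$$\int_tS(h,\,2u_1+\ell_1,\dots,2u_t+\ell_t,\,z_{t+1},\dots,z_r)=0$$
for all choices of $\ell_1,\dots,\ell_t$ and all integral linear forms $z_j$ in $h,u_1,\dots,u_t$.

Setting $u_{m+1}=\dots=u_r=0$ defines a homomorphism $\bar{\mathcal A}\to\bar{\mathcal A}_m$. It sends $y_{m+1},\dots,y_r$ to linear forms which we may prescribe freely. So if the proposition fails, $Q$ is $m$-null. Note also that a $0$-null polynomial is zero, since it vanishes at $y_j=a_jh$ for all integers $a_j$.

We claim that if $S$ is $t$-null and $j>t\ge1$, then $\partial S/\partial y_j$ is $(t-1)$-null. Let $\ell_1,\dots,\ell_{t-1}$ be given, together with linear forms $z_t,\dots,z_r$ in $h,u_1,\dots,u_{t-1}$. Put $\ell_t=z_t$ and replace $z_j$ by $z_j+\lambda(u_t+\ell_t)$, where $\lambda\in\mathbb Z$. The integral of $S$ is a polynomial in $\lambda$ which vanishes identically. Its linear term gives
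$$\int_t(u_t+\ell_t)\,\frac{\partial S}{\partial y_j}=0.$$
Because $u_t(u_t+\ell_t)=0$, we may set $u_t=0$ in the second factor, which replaces $y_t$ by $z_t$. Finally, $\int_t(u_t+\ell_t)g=\int_{t-1}g$ for $g\in\bar{\mathcal A}_{t-1}$. This proves the claim.

Suppose that $Q$ is $m$-null. Applying the claim $m$ times, we obtain
$$\frac{\partial^mQ}{\partial y_{j_1}\cdots\partial y_{j_m}}=0\qquad\text{whenever } j_i\ge m+2-i\ \text{ for all } i. \tag{A.1}$$
By symmetry, $Q$ contains a monomial whose $y$-exponents satisfy $\nu_r\ge\dots\ge\nu_1$ and $\sum\nu_i\ge m$. List the index $r$ exactly $\nu_r$ times, then $r-1$ exactly $\nu_{r-1}$ times, and so on. Let $j_1,\dots,j_m$ be the first $m$ entries. No index is skipped before the list ends, so $j_i\ge r+1-i\ge m+2-i$. The corresponding derivative of this monomial is nonzero, and no other monomial of $Q$ can cancel it. This contradicts (A.1). $\square$
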